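# Contracting Maps, Volume and Scalar Curvature

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A smooth map between Riemannian manifolds is *contracting* if it is $1$-Lipschitz. Lohkamp [Lo] showed, with no spin or dimension hypothesis, that a contracting map $M^n\to S^n$ of non-zero degree forces $scal\le\sigma_n$ at some point of $M$. For questions of convergence a single point is too little, since it may lie in a bubble or a thin tube that disappears in the limit. We show that the curvature bound is attained on a set of definite size. We also show that, once volume is taken into account, the sphere can be replaced by *any* manifold, with the sharp constant.

All manifolds are oriented, $n\ge3$, closed manifolds are connected, and $B_\delta(p)$ is a closed ball. No spin structure is assumed.

**Theorem 1 (Contractions onto Arbitrary Manifolds)** *Let $X^n$ be a closed Riemannian manifold. There are $c,\delta_0>0$, depending on $X$, and $N$, depending only on $n$, with the following property. If $M^n$ is closed and $f:M\to X$ is contracting of degree $d\neq0$, then for all $p\in X$ and $0<\delta\le\delta_0$*
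$$
Vol(M)-|d|\,Vol(X)+\int_{f^{-1}(B_\delta(p))}\big(scal_X(p)+\delta-scal_M\big)_+^{n/2}\ \ge\ c\,\delta^N|d| .
$$

The same method shows that lower scalar curvature bounds survive *volume preserving intrinsic flat convergence*. This means that $M_i$ converges to an integral current space $M_\infty$ in the sense of Sormani and Wenger [SW], and that $Vol(M_i)$ converges to the mass of $M_\infty$. We call an open subset of the completion of $M_\infty$ *smooth* if it carries a smooth Riemannian metric which locally induces the distance, and the current has weight one there.

**Theorem 2 (Intrinsic Flat Limits)** *Let closed Riemannian manifolds $M_i^n$ converge to $M_\infty$ in the volume preserving intrinsic flat sense. Assume $scal(M_i)\ge\sigma$ or, more generally,*
$$\int_{M_i}(\sigma-scal)_+^{n/2}\to0 .$$
*Then $scal\ge\sigma$ on every smooth open subset of $M_\infty$.*

For the round sphere no volume term is needed.

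**Theorem 3 (Contractions onto the Sphere)** *For every $\delta>0$ there is $c(n,\delta)>0$ such that any contracting map $f:M^n\to S^n$ from a closed manifold satisfies*
$$
\int_M\big(n(n-1)+\delta-scal_M\big)_+^{n/2}\ \ge\ c(n,\delta)\,|\deg f| .
$$

Lower scalar curvature bounds are known to pass to $C^0$-limits of metrics, by Gromov [G1] and Bamler [Ba]. The corresponding question for intrinsic flat limits goes back to Gromov [G2] and, in the volume preserving form, to Sormani [So]. Theorem 2 answers it on the smooth part of the limit, in all dimensions $n\ge 3$. Convergence of distances alone is not enough, by [LT] and [KX]. The closest result we know of is the three-dimensional theorem of Mazurowski and Yao [MY], where the convergence is given by maps with Lipschitz constants tending to $1$ and the volumes converge.

Theorem 3 contains Llarull's inequality $\min scal_M\le n(n-1)$ for contracting maps. That inequality is due to [Ll] in the spin case and to [WWXZ] in general.

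**Applications** Theorem 1 immediately gives a pointwise estimate with a Hölder rate.

**Corollary 1 (Almost Equal Volumes)** *In Theorem 1 let $Vol(M)\le(1+\varepsilon)|d|\,Vol(X)$, with $\varepsilon>0$ small. Then for each $p\in X$ there is $z\in M$ with*
$$dist(f(z),p)\le C\varepsilon^{1/N}\quad\text{and}\quad scal_M(z)\le scal_X(p)+C\varepsilon^{1/N},$$
*where $C$ depends only on $X$.*

The next result extends the $C^0$-theorem. It is proved in Section 5.

**Corollary 2 (Convergence in Measure)** *Let $g_i,g$ be smooth metrics on a closed manifold, with $g_i\ge\Lambda^{-2}g$ for a fixed $\Lambda$. Assume $g_i\to g$ in measure, $Vol(g_i)\to Vol(g)$ and $\int(\sigma-scal(g_i))_+^{n/2}dV_{g_i}\to0$. Then $scal(g)\ge\sigma$.*

By [O2], a metric with $scal\ge0$ on a closed aspherical manifold is flat. Hence Theorem 2 yields:

**Corollary 3 (Aspherical Limits)** *A closed aspherical Riemannian manifold which is a volume preserving intrinsic flat limit of manifolds with $\int(-scal)_+^{n/2}\to0$ is flat.*

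**Remark** 1. The main tool is a Schoen–Yau descent [SY] by Gromov's $\mu$-bubbles [G3], in which we also keep track of weighted volume. A degree estimate of this type appears in [O1, §5]. There the lapse of the bubbles enters both the curvature and the coarea bound. The map is also moved off the target near singular sets, at a cost paid by distance potentials. Both ideas reappear here. For sharp constants we need in addition that the curvature cost is, up to an arbitrarily small error, the potential $|H|^2-2\|dH\|_1$ known from Dirac–Callias operators.

2. Other treatments of singular sets in the descent are [Lo], [BW] and [BZ]. As in [Lo], we use a Hardy inequality. The proofs of the theorems do not rely on these papers or on [O1].

3. The exponent $N$ is not optimal. We make no claim at non-smooth points of $M_\infty$, nor for maps that only contract areas. $\square$

## 2. The General Setup

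For a positive function $\rho$ put
$$S(\rho)=scal-4\rho^{-1}\Delta\rho,\qquad \Delta_\rho=\Delta+2\langle\nabla\log\rho,\nabla\,\cdot\,\rangle .$$
Then $S(\rho\varphi)=S(\rho)-4\varphi^{-1}\Delta_\rho\varphi$.

Fix an odd smooth function $h:(-1,1)\to\mathbb R$ with $h'\ge1$, with $h(s)=s$ for $|s|\le\frac12$, and with $h(s)=(1-s)^{-2}$ near $s=1$. Fix $\theta\in(0,\frac18]$ with $8\theta h'\le1+h^2$.

**Definition of the data $\mathbf D_k$**: Let $M^k$ be a compact Riemannian manifold, possibly disconnected and with boundary. Let $\rho>0$, $a\ge1$ and $F:M\to\mathbb R^k$ be smooth. On $D=F^{-1}((-1,1)^k)$ put
$$
H_j=a\,h(F_j),\qquad W=|H|^2-2\|dH\|_1 .
$$
Here $\|dH\|_1$ is the trace norm, that is, the maximum of $\sum_j|e_jH_j|$ over orthonormal frames. We call $(M,\rho,F,a)$ a datum $\mathbf D_k$ if, for some constants $\kappa,\gamma>0$,

* **(D1)** $F(\partial M)\cap[-1,1]^k=\emptyset$ and $|\nabla F_j|\le\theta a$ for all $j$;
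* **(D2)** $S(\rho)+W+k\kappa(\rho^{1/k}-a)\ge\gamma$ on $D$.

The degree of $F$ over the cube is then defined. By (D1), every unit vector $e$ satisfies
$$
|eH_j|\le|H_j|\,|e\log a|+\tfrac18(a^2+H_j^2).\tag{1}
$$

**Proposition 2.1 (Mass Estimate)** *Every datum $\mathbf D_k$ satisfies $|\deg F|\le\int_Ma\rho^2$.*

The estimate does not involve $\kappa$. This will allow us to take $\kappa$ small. We prove it by induction, passing from $\mathbf D_k$ to a datum $\mathbf D_{k-1}$ with the same $|\deg F|$ and no larger mass $\int a\rho^2$.

**Definition of the bubble $\Sigma$**: Embed $M$ in its double $\hat M$, and extend the metric, $a\ge1$, $F$ and $\rho>0$ smoothly. We can make the integral of $(a+|\nabla F_1|)\rho^2$ over $\hat M\setminus M$ as small as we like. Put $H_1=\pm\infty$ where $\pm F_1\ge1$. Among sets of finite perimeter minimize
$$
\mathcal E(\Omega)=\int_{\partial\Omega}\rho^2+\int_{\Omega\,\triangle\,\{F_1<0\}}|H_1|\,\rho^2 .
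$$
A minimizer $\Omega$ exists by compactness and Fatou's lemma. Let $\Sigma$ be its boundary, with outer normal $\nu$.

We have $\max_\Sigma|F_1|<1$. Indeed, if $F_1(x)\ge1-\eta$, then $H_1\ge(2\eta)^{-2}$ on a ball $B$ about $x$ of radius $r$ comparable to $\eta$. On $B$ the field $\nabla\,dist_x^2/2r$ has length at most $1$ and $\rho^2$-weighted divergence at most $C/r$. For small $\eta$ this is less than $H_1$. By the divergence theorem, removing $B$ from $\Omega$ lowers $\mathcal E$ unless $\Omega\cap B$ is null. The case $F_1\le-1+\eta$ is symmetric.

Thus $\Sigma$ is an almost minimizing boundary. Put $m=k-1$. We use the standard regularity theory [Si], [Ma]:

* $\Sigma$ is smooth outside a compact set $\mathcal S$ of Hausdorff dimension at most $m-7$, which is empty for $m\le6$.
* Blow-ups of $\Sigma$, with varying centres, subconverge to minimizing boundaries in $\mathbb R^k$. Limits of singular points are singular.

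**Area**: Compare $\Omega$ with $\{F_1<t\}$ and average over $|t|\le\frac12$. The coarea formula gives
$$
\int_\Sigma\rho^2\le\int_{\hat M}\big(|\nabla F_1|+\tfrac a2\big)\rho^2\le\int_Ma\rho^2 .\tag{2}
$$

**Degree**: Put $\bar F=(F_2,\dots,F_k)$. Let $\omega$ be an $m$-form of integral $1$ supported in $(-1,1)^m$. By (D1), the closed form $\bar F^*\omega$ vanishes near $\partial M\cap\{|F_1|\le1\}$. By Stokes' theorem its integral over $\Sigma\cap M$ equals its integral over a regular level $\{F_1=t\}\cap M$ with $|t|<1$. Hence
$$
\int_{\Sigma\cap M}\bar F^*\omega=\pm\deg F.\tag{3}
$$

**Stability**: On $\Sigma\setminus\mathcal S$ the weighted mean curvature is $-H_1$. Let $A$ be the second fundamental form and put
$$P=|A|^2+Ric(\nu,\nu)-2\nabla^2\log\rho\,(\nu,\nu).$$
The second variation gives $\int_\Sigma(|\nabla\varphi|^2+(\partial_\nu H_1-P)\varphi^2)\rho^2\ge0$. The Gauss equation gives $2P=S_M(\rho)-S_\Sigma(\rho)+H_1^2+|A|^2$. So for $\varphi\in C_c^\infty(\Sigma\setminus\mathcal S)$,
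$$
\int_\Sigma\big(2|\nabla\varphi|^2+Q\varphi^2\big)\rho^2\ge0,\qquad Q:=S_\Sigma(\rho)-S_M(\rho)-H_1^2+2\partial_\nu H_1.\tag{4}
$$

**The case $k=1$**: Here $\Sigma$ is a finite set and (4) says $S_M(\rho)+H_1^2-2\partial_\nu H_1\le0$. By (D2), $\rho>a\ge1$ at each point of $\Sigma\cap M$. By (3) there are at least $|\deg F|$ such points. Now (2) proves Proposition 2.1 for $k=1$.

## 3. Singular Bubbles and $\mathbf D_k\rhd\mathbf D_{k-1}$

Let $k\ge2$. In this section constants may depend on the datum and on $\Sigma$, and derivatives are taken along $\Sigma$. The weighted scalar curvature allows the coefficient $4$ in front of $|\nabla\varphi|^2$, whereas (4) uses only $2$. We spend the difference on a Hardy potential.

**Lemma 3.1 (Hardy Function)** *If $\mathcal S\ne\emptyset$, there is a smooth $\psi>0$ on $\Sigma\setminus\mathcal S$, comparable to $dist(\cdot,\mathcal S)^{-2}$, with*
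$$
|\nabla\psi|\le C\psi^{3/2},\qquad-\Delta_\rho\psi\ge\frac{|\nabla\psi|^2}{2\psi}+c\psi^2-C .
$$

**Proof** We have $m\ge7$. Put $s=m-\frac{13}2$.

There is $\mu>0$ such that, for $x\in\mathcal S$ and $R\le\mu$, the set $\mathcal S\cap B_R(x)$ is covered by balls centred in $\mathcal S$ with radii $R_i\in[\mu R,R/2]$ and $\sum R_i^s\le R^s$. Otherwise take a blow-up limit of counterexamples with $\mu\to0$. Its singular set is $\mathcal H^s$-null. So its part in the closed unit ball has a finite open cover by balls with $\sum R_i^s$ arbitrarily small. This cover also works for the approximating singular sets, after recentring and doubling the radii, which is a contradiction.

Iterate this covering until the radii drop below $r$. It follows that an $r$-separated subset of $\mathcal S\cap B_R(x)$ has at most $C(R/r)^s$ points, for $r\le R$.

Embed $\hat M$ isometrically in a Euclidean space. Then $\Sigma$ has bounded mean curvature vector there. For dyadic $r\le\operatorname{diam}\hat M$ let $P_r$ be a maximal $r$-separated subset of $\mathcal S$. With $b=m-3$ and $q_{r,p}=r^2+|x-p|^2$ put
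$$
\psi_0=\sum_r\sum_{p\in P_r}r^{b-3}q_{r,p}^{-b/2}.
$$
Write $\mathsf d=dist(x,\mathcal S)$. By the packing bound, the inner sum is at most $Cr^{1/2}\max(r,\mathsf d)^{-7/2}$, and its gradient is at most $Cr^{1/2}\max(r,\mathsf d)^{-9/2}$. A single term with $r$ comparable to $\mathsf d$ is at least $c\,\mathsf d^{-3}$. So $\psi_0$ is smooth off $\mathcal S$, is comparable to $\mathsf d^{-3}$, and has $|\nabla\psi_0|\le C\mathsf d^{-4}$.

Since $\Delta_\rho q_{r,p}=2m+O(|x-p|)$ and $|\nabla q_{r,p}|^2\le4q_{r,p}$, we have
$$
-\Delta_\rho q_{r,p}^{-b/2}\ge b\,(1-C|x-p|)\,q_{r,p}^{-b/2-1}\ge\tfrac b2\,q_{r,p}^{-b/2-1}-C .
$$
Also $\sum_rr^{b-3}\#P_r\le C\sum_r r^{1/2}<\infty$. Hence $-\Delta_\rho\psi_0\ge c\,\mathsf d^{-5}-C$. The function $\psi=\psi_0^{2/3}$ has the stated properties. $\square$

**Definition of $a'$ and $F'$**: If $\mathcal S=\emptyset$, take $\chi=1$, $\Gamma=0$, $a'=a$ and $F'=\bar F$. Otherwise, for a small $\tau>0$ put
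$$
\chi=\sqrt{1+\tau\psi},\qquad a'=\chi a,\qquad\Gamma=-\frac{2\Delta_\rho(\chi^2)}{\chi^2}.
$$
By Lemma 3.1,
$$
\Gamma\ge\frac\tau{\chi^2}\Big(\frac{|\nabla\psi|^2}\psi+c\psi^2-C\Big).\tag{5}
$$

The compact set $\bar F(\mathcal S)\subset\mathbb R^m$ has measure zero. Choose $y\in(-1,1)^m$ outside it. Choose $\lambda_\infty>1$ so large that the dilation by $\lambda_\infty$ about $y$ moves $\bar F(\mathcal S)$ off $[-1,1]^m$. Put
$$
F'=y+\lambda(\psi)(\bar F-y).
$$
Here $\lambda$ is a smooth nondecreasing function that equals $1$ on $[0,T]$, is eventually equal to $\lambda_\infty$, and satisfies $\lambda'(t)\le\eta/t$. Such a function exists for all $T,\eta>0$.

On $\Sigma\cap M$ we have $|\nabla F'_j|\le\lambda\theta a+C\eta\,\psi^{1/2}$, and $F'=\bar F$ where $\psi\le T$. Given $\tau$, we take $T$ large and $\eta$ small, and obtain $|\nabla F'_j|\le\theta a'$.

The set $\{x\in(\Sigma\setminus\mathcal S)\cap M:F'(x)\in[-1,1]^m\}$ is compact and misses $\partial M$. Let $M'\subset(\Sigma\setminus\mathcal S)\cap M$ be a compact smooth domain containing it in its interior. Then (D1) holds for $(M',F',a')$.

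The maps $F'$ and $\bar F$ have the same local degree at $y$. Applying (3) with $\omega$ supported near $y$ gives $|\deg F'|=|\deg F|$. The cube is convex, so the new set $D'$ lies in $D$.

**Definition of $\rho'$**: Integration by parts gives $\int2|\nabla\varphi|^2\rho^2\ge\int\Gamma\varphi^2\rho^2$. Together with (4), this shows that $-4\Delta_\rho+Q-\Gamma$ is nonnegative on $C_c^\infty(\Sigma\setminus\mathcal S)$. On a compact smooth domain in $\Sigma\setminus\mathcal S$ containing $M'$ in its interior, solve the Dirichlet problem
$$
(-4\Delta_\rho+Q-\Gamma+\kappa a')\varphi=\kappa .
$$
The solution is positive in the interior. Put $\rho'=\rho\varphi$.

Multiplying the equation by $\varphi$ gives $\int a'\varphi^2\rho^2\le\int\varphi\rho^2$. By Cauchy–Schwarz, $a'\ge1$ and (2),
$$
\int_{M'}a'\rho'^2\le\int_\Sigma\rho^2\le\int_Ma\rho^2 .
$$

**Verification of (D2)**: The equation for $\varphi$ says
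$$
S_\Sigma(\rho')=S_M(\rho)+H_1^2-2\partial_\nu H_1+\Gamma+\kappa/\varphi-\kappa a' .
$$
By the inequality of the means, $1/\varphi+m(\rho\varphi)^{1/m}\ge k\rho^{1/k}$.

At a point of $D'$ let $e_2,\dots,e_k$ be a frame realizing $\|dH'\|_1$, where $H'_j=a'h(F'_j)$, and let $e_1=\nu$. Put $E_j=H_j^2-2|e_jH_j|$, and define $E'_j$ likewise for $j\ge2$. Then
$$
S_\Sigma(\rho')+W'+m\kappa(\rho'^{1/m}-a')\ \ge\ S_M(\rho)+E_1+\sum_{j\ge2}E'_j+\Gamma+k\kappa(\rho^{1/k}-\chi a).\tag{6}
$$
If $\mathcal S=\emptyset$, the right side is at least $\gamma$ by (D2). Otherwise we show that it is at least $\gamma/2$. It does not involve $\varphi$, and the constants below do not depend on $\tau$, $T$ or $\eta$.

*Where $\psi\le T$.* Here $H'_j=\chi H_j$. Write $\bar H=(H_2,\dots,H_k)$. By (1), $2|e_jH_j|\le\frac12H_j^2+C$. Using $\chi-1\le\frac12(\chi^2-1)$ we get
$$
\sum_{j\ge2}(E'_j-E_j)\ge(\chi^2-1)\big(\tfrac34|\bar H|^2-C\big)-2|\bar H||\nabla\chi|\ge-C\tau\psi-\frac{\tau|\nabla\psi|^2}{3\chi^2\psi}.
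$$
By (D2) and (5), the right side of (6) is at least
$$
\gamma+\tau\Big(\frac{c\psi^2}{1+\tau\psi}-C\psi-C\Big).
$$
For small $\tau$ the bracket is bounded below uniformly in $\psi$ and $\tau$, as one sees by separating the cases $\tau\psi\le1$ and $\tau\psi\ge1$. So this is at least $\gamma/2$ for small $\tau$.

*Where $\psi\ge T$.* We may assume $T\ge1/\tau$. Applying (1) to $H'$ gives
$$
\sum_{j\ge2}E'_j\ge-\tfrac43|\nabla\log a'|^2-\tfrac m4a'^2\ge-\frac{\tau|\nabla\psi|^2}{2\chi^2\psi}-C\chi^2 .
$$
The terms $S_M(\rho)$ and $E_1$ are bounded below. By (5), the right side of (6) is at least $\frac c2\psi-C\tau\psi-C$. For small $\tau$ and large $T$ this exceeds $\gamma$.

Thus $(M',\rho',F',a')$ is a datum $\mathbf D_{k-1}$ with $|\deg F'|=|\deg F|$ and no larger mass. This proves Proposition 2.1. $\square$

## 4. Bounded Test Functions

We now use Proposition 2.1 to produce test functions that are bounded from above and have definite $L^2$-norm. Such functions cannot concentrate on a set of small volume.

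For a vector field $Y$ put $Z_Y=2\operatorname{div}Y-|Y|^2$. If $Y$ is supported in the interior, expanding $\int|2\nabla\rho+\rho Y|^2\ge0$ gives
$$
\int4|\nabla\rho|^2\ge\int Z_Y\,\rho^2.\tag{7}
$$

**Proposition 4.1 (Size Estimate)** *Let $(M^k,F,a)$ satisfy (D1), with $a$ constant. Let $Y$ be a smooth vector field supported in the interior of $M$, and let $E\ge0$ be continuous. Assume $|Z_Y|\le K$ and $E\le K$, where $0<\delta\le1\le K$, and*
$$
scal+W+Z_Y\ge\delta-E\quad\text{on }D .
$$
*Then $\int_ME\ge c_k\,(\delta/aK)^{2k+1}|\deg F|$.*

**Proof** Choose a smooth $V$ within $\delta/8$ of $\frac34\delta-Z_Y-E$, and put $\kappa=\delta/(8ka)$. For $0<t\le1$ solve
$$
-4\Delta\rho+(V-\tfrac\delta8)\rho+k\kappa\rho^{1+1/k}=t
$$
with Neumann boundary conditions. A small positive constant is a subsolution, and $L=(40aK/\delta)^k$ is a supersolution. So there is a smooth solution with $0<\rho\le L$. On $D$,
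$$
S(\rho)+W+k\kappa(\rho^{1/k}-a)=scal+W-V+t/\rho\ge\delta/8 .
$$
Proposition 2.1 gives $\int\rho^2\ge|\deg F|/a$. On the other hand, multiplying the equation by $\rho$ and using (7) gives
$$
\int(\tfrac\delta2-E)\rho^2\le t\int\rho\le tL\,Vol(M).
$$
Letting $t\to0$, we obtain $\delta|\deg F|/2a\le L^2\int E$. $\square$

We apply this to two models. Both use the following two estimates.

Suppose $|\nabla F_j|\le\Lambda/\ell$, and $a\ell$ is large in terms of $\Lambda$ and $k$. Then $|\nabla F_j|\le\theta a$ and $\|dH\|_1\le C(a\ell)^{-1}(a^2+|H|^2)$. Since $|H|\ge a|F|$, on $D$ we have
$$
W\ge-Ca/\ell,\qquad W\ge a^2/8\ \text{ where }|F|\ge\tfrac12,\qquad H=aF\ \text{ where }|F|\le\tfrac12.\tag{8}
$$

Next fix a smooth $\beta:\mathbb R\to[0,1]$ with $\beta=0$ on $(-\infty,\frac14]$ and $\beta=1$ on $[\frac12,\infty)$. For a function $r$ with $|\nabla r|\le1$ put $\vartheta=\beta(r/\ell)^8$. Suppose $a/8\le|Y_0|\le a$ and $|\operatorname{div}Y_0|\le Ca/\ell$ on $\{\ell/4\le r\le\ell/2\}$. Then on $\{r\le\ell/2\}$,
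$$
Z_{(1-\vartheta)Y_0}-Z_{Y_0}\ge a^2\Big(\frac\vartheta{64}-\frac{C\vartheta^{7/8}}{a\ell}\Big)\ge-Ca^2(a\ell)^{-8}.\tag{9}
$$

**Proposition 4.2 (The Cone Model)** *Let $f:M^n\to S^n$ be contracting, with $M$ closed and $scal_M\ge-1$. Let $0<\delta\le1$ and $s=n(n-1)+\delta$. Then $\int_M(s-scal_M)_+\ge c(n,\delta)|\deg f|$.*

**Proof** Put $k=n+1$ and $\ell=1$. Choose a smooth convex $w>0$ on $\mathbb R$ which is constant for $t\le0$, has $w'=1$ for $t\ge t_1$, and satisfies $ww''\le\delta/4n$. This is possible because $\int^\infty dt/(1+t)$ diverges. Replacing $w$ by $\lambda w(\cdot/\lambda)$, we can make $w_1=w(t_1)$ as small as we like.

Give $\mathcal N=[t_-,t_+]\times M$ the metric $dt^2+w^2g$, where $t_-=-3\sqrt k-3$ and $w(t_+)=2\sqrt k$. With $E=w^{-2}(s-scal_M)_+$ we have
$$
scal_{\mathcal N}=w^{-2}\big(scal_M-n(n-1)w'^2-2nww''\big)\ge\frac\delta{2w^2}-E .
$$

Put $F=w(t)f-v(t)e$, where $e\in S^n$ is fixed, $v=0$ for $t\ge0$, $|v'|\le1$ and $v(t_-)=2\sqrt k+1$. Then $F(\partial\mathcal N)$ misses the cube, $|\nabla F_j|\le3$ and $|\deg F|=|\deg f|$.

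Put $Y_0=aw\,\partial_t$ and $Y=\zeta(t)(1-\beta(w)^8)Y_0$. Here $\zeta$ takes values in $[0,1]$, vanishes near $t_-$, equals $1$ for $t\ge0$, and has $|\zeta'|\le1$.

For $t\ge t_1$ the map $F$ is contracting and $|F|=w$. Where also $w\le\frac12$, we have $W\ge a^2w^2-2ak$ and $Z_{Y_0}=2ak-a^2w^2$. So (8) and (9) give $W+Z_Y\ge-Ca^{-6}$ on $D\cap\{t\ge t_1\}$. Fix $a$ so large that $Ca^{-6}\le\delta/16k$.

For $t\le t_1$ we have $W+Z_Y\ge-Ca-a^2w_1^2$. For small $w_1$ this loss is less than $\delta/4w_1^2$.

Since $w^2\le4k$, it follows that $scal_{\mathcal N}+W+Z_Y\ge\delta/16k-E$ on $D$. All choices depend only on $n$ and $\delta$. Proposition 4.1 gives the claim. $\square$

For a Lipschitz map $f$ between $n$-manifolds, let $\mathfrak e(f)$ be the pointwise distance of $df$ from the orientation preserving linear isometries.

**Proposition 4.3 (The Local Model)** *For $X^n$ closed and $\Lambda\ge1$ there are $c,\delta_0>0$, and $N_0$ depending only on $n$, with the following property. Let $M^n$ be closed and let $f:M\to X$ be $\Lambda$-Lipschitz of degree $d$. Let $p\in X$, $0<\delta\le\delta_0$, $s=scal_X(p)+\delta$ and $M_p=f^{-1}(B_\delta(p))$. If $scal_M\ge-\Lambda$ on $M_p$, then*
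$$
\int_{M_p}\big(\mathfrak e(f)+(s-scal_M)_+\big)\ge c\,\delta^{N_0}|d| .
$$

**Proof** Only points over $B_{\delta/2}(p)$ will be used. Approximating $f$ uniformly and in $W^{1,1}$ by smooth $2\Lambda$-Lipschitz maps, we may assume that $f$ is smooth.

Let $x$ be normal coordinates at $p$. For small $\ell$ put $a=\ell^{-3/2}$ and $b=a/\ell$. Regard $Ric_p$ as an endomorphism of $\mathbb R^n$, and consider on $X$
$$
H_0=bx,\qquad Y_0=bx-\tfrac12Ric_p\,x .
$$
For $|x|\le\ell$, the expansion of the metric and the Gauss lemma give
$$
\begin{aligned}
\|dH_0\|_1&=b\big(n+\tfrac16Ric_p(x,x)\big)+O(b\ell^3),\\
\operatorname{div}Y_0&=b\big(n-\tfrac13Ric_p(x,x)\big)-\tfrac12scal_X(p)+O(b\ell^3),\\
|Y_0|^2&=b^2|x|^2-b\,Ric_p(x,x)+O(\ell^2).
\end{aligned}
$$
In $|H_0|^2-2\|dH_0\|_1+Z_{Y_0}$ the terms containing $Ric_p(x,x)$ cancel. Moreover $b\ell^3=\ell^{1/2}$ and $a^2(a\ell)^{-8}=\ell$. So by (9), the field $Y_1=(1-\beta(|x|/\ell)^8)Y_0$ satisfies
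$$
|H_0|^2-2\|dH_0\|_1+Z_{Y_1}\ge-scal_X(p)-C\ell^{1/2}\qquad\text{for }|x|\le\ell/2.\tag{10}
$$

Let $M_0=\{|x\circ f|\le R\}$ for a regular value $R\in(2\sqrt n\,\ell,3\sqrt n\,\ell)$, and put $F=x\circ f/\ell$. For small $\ell$, (D1) holds and $\deg F=d$.

Define $Y$ on $M_0$ by $\iota_YdV_M=f^*(\iota_{Y_1}dV_X)$. Then
$$\operatorname{div}Y=\det(df)\,(\operatorname{div}Y_1)\circ f,\qquad |Y|\le(1+C\mathfrak e(f))\,|Y_1|\circ f .$$
Also $\|d(H_0\circ f)\|_1\le(1+\mathfrak e(f))\,\|dH_0\|_1\circ f$.

Put $E=C_1a^2\mathfrak e(f)+(s-scal_M)_+$ with $C_1$ large. Choose $\ell=c_1\delta^2$, with $c_1$ so small that $C\ell^{1/2}\le\delta/2$. By (10),
$$scal_M+W+Z_Y\ge\delta/2-E\qquad\text{where }|F|\le\tfrac12 .$$
On the rest of $D$ the same holds by (8), since $Y=0$ there and $a$ is large. Finally $|Z_Y|,E\le Ca^2$, and $a$ is a constant multiple of $\delta^{-3}$. Proposition 4.1 gives the claim. $\square$

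## 5. Conformal Deformations

We now remove the pointwise lower bounds on $scal_M$, and allow the map to have a large differential on a small set. Both are achieved by enlarging the metric conformally. Put $q=\frac{n+2}{n-2}$, so that $u^{4/(n-2)}g$ has volume element $u^{q+1}dV$.

**Lemma 5.1 (Conformal Enlargement)** *Let $(M^n,g)$ be closed, let $K\subset M$ be compact, let $s\in\mathbb R$, and let $\psi\ge1$ be Lipschitz. Suppose*
$$
\int_K(s-scal)_+^{n/2}+\int_M\big(|\nabla\psi|^2+(\psi-1)^{q+1}\big)<I .
$$
*Then there is a smooth $u\ge\max(1,\psi/2)$ such that $\tilde g=u^{4/(n-2)}g$ satisfies*
$$
scal(\tilde g)\ge(s+1)u^{1-q}-1\ \text{ on }K,\qquad Vol_{\tilde g}\{u>1+\eta\}\le C\eta^{-N_1}I\ \text{ for }0<\eta\le1 .
$$
*Here $C$ and $N_1$ depend only on $n$.*

**Proof** Replace $\psi$ by a smooth function $\ge1$ close to it in $C^0$ and $H^1$. Choose a smooth $P\ge0$ with $scal+P\ge s$ on $K$ and
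$$\int_M\big(P^{n/2}+|\nabla\psi|^2+(\psi-1)^{q+1}\big)<I .$$
Let $\zeta\ge0$ be smooth and nondecreasing, vanishing exactly on $(-\infty,0]$. With $b_n=\frac{4(n-1)}{n-2}$ solve
$$
-b_n\Delta u+u^q-u=Pu+t\,\zeta(\psi-u).
$$
The constant $1$ is a subsolution and a large constant is a supersolution, so there is a solution $u\ge1$. At a negative minimum of $u-\psi$ we have $t\zeta(\psi-u)\le-b_n\Delta\psi+\psi^q$. Hence $u\ge\psi-\frac14$ for large $t$. The curvature bound follows from $scal(\tilde g)\,u^q=-b_n\Delta u+scal\cdot u$.

Multiply the equation by $\phi=(u-\psi-\eta/3)_+$. The term with $\zeta$ drops out, and
$$
\int(u^q-u)\phi\le\frac{b_n}4\int|\nabla\psi|^2+\int Pu\phi .
$$
Where $\phi>0$ we have $u^q-u\ge2c\eta u^q$. Separating the cases $P\le c\eta u^{q-1}$ and $P>c\eta u^{q-1}$ gives
$$Pu\phi\le c\eta u^q\phi+C\eta^{-(n-2)/2}P^{n/2}.$$
Thus $\int u^q\phi\le C\eta^{-n/2}I$.

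Where $u>1+\eta$, either $\psi-1\ge(u-1)/3$ or $\phi\ge(u-1)/3$. Also $u\le2(u-1)/\eta$ there. The volume bound follows. $\square$

**Proof of Theorem 3** We may assume $\delta\le1$. Apply Lemma 5.1 with $K=M$, $\psi=1$, $s=n(n-1)+\delta$, and any $I>\int(s-scal)_+^{n/2}$. The map $f$ is still contracting for $\tilde g$, and $scal(\tilde g)\ge-1$.

If $\eta$ is a small multiple of $\delta$, then $scal(\tilde g)\ge n(n-1)+\delta/2$ where $u\le1+\eta$. Proposition 4.2, applied with $\delta/2$, gives $c(n,\delta)|\deg f|\le C\eta^{-N_1}I$. $\square$

**Proposition 5.2 (Almost Isometric Maps)** *For $X^n$ closed and $\Lambda\ge1$ there are $c,\delta_0>0$, and $N_2$ depending only on $n$, with the following property. Let $M^n$ be closed, let $f:M\to X$ be Lipschitz of degree $d>0$, and assume $Vol(M)\le\Lambda d$. Let $\psi\ge1$ be Lipschitz with $|df|\le\Lambda\psi^{2/(n-2)}$. Then, with $\delta$, $s$ and $M_p$ as in Proposition 4.3,*
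$$
\int_{M_p}\Big(\min(\mathfrak e(f),1)+(s-scal_M)_+^{n/2}\Big)+\int_M\big(|\nabla\psi|^2+(\psi-1)^{q+1}\big)\ge c\,\delta^{N_2}d .
$$

**Proof** Suppose the left side is less than $\varepsilon d$. Apply Lemma 5.1 with $K=M_p$ and $I=\varepsilon d$. For $\tilde g$ the map $f$ is $C\Lambda$-Lipschitz and $scal(\tilde g)\ge-C$ on $M_p$. So Proposition 4.3 applies, and its integrand is bounded by $C$.

The set $\{u>1+\eta\}$ contributes at most $C\eta^{-N_1}\varepsilon d$ to the integral. On the rest of $M_p$ we have $dV_{\tilde g}\le C\,dV_g$, and the integrand is at most $C\min(\mathfrak e(f),1)+C\eta$, with $\mathfrak e(f)$ taken in the metric $g$. Hence
$$
c\,\delta^{N_0}\le C\big(\varepsilon+\eta+\eta^{-N_1}\varepsilon\big).
$$
Take for $\eta$ a small multiple of $\delta^{N_0}$. $\square$

We also use the stability of the inequality of the means. An $n\times n$ matrix $A$ with Hilbert–Schmidt norm $|A|^2\le n$ satisfies
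$$
dist(A,SO(n))^2\le C_n(1-\det A).\tag{11}
$$

**Proof of Theorem 1** Orient $M$ so that $d>0$. Write the left side of the asserted inequality as $\varepsilon d$. Both of its summands are nonnegative, and we may assume $\varepsilon\le1$. Then $Vol(M)\le Cd$ and
$$\int_M(1-\det df)=Vol(M)-d\,Vol(X)\le\varepsilon d .$$
By (11) and Cauchy–Schwarz, $\int_M\mathfrak e(f)\le C\sqrt\varepsilon\,d$. Proposition 5.2 with $\psi=1$ gives $C\sqrt\varepsilon\ge c\,\delta^{N_2}$. $\square$

**Proof of Corollary 2** For any $\eta>0$, the set $\{|g_i-g|\le\eta\}$ has $g_i$-volume at least $(1-C\eta)Vol(g)-o(1)$. Since the total volumes converge, the identity map from $g_i$ to $g$ has $\int\min(\mathfrak e,1)\,dV_{g_i}\to0$. If $scal(g)(p)<\sigma$, this contradicts Proposition 5.2 with $\psi=1$ and a fixed small $\delta\le\sigma-scal(g)(p)$. $\square$

## 6. Intrinsic Flat Limits

It remains to prove Theorem 2. Intrinsic flat convergence provides no maps from $M_i$ to the limit, so we construct maps to which Proposition 5.2 applies.

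By [SW, Th. 4.2], the $M_i$ and $M_\infty$ embed in one complete metric space $\mathcal Z$, preserving distances, so that their currents $T_i$ converge weakly to the current $T$ of $M_\infty$ in the sense of [AK]. Mass is lower semicontinuous on open sets, and the total masses converge. Hence the volume measures of the $M_i$ converge weakly to the mass measure $\|T\|$.

Suppose $scal(p)<\sigma$ at a point $p$ of a smooth open set $U$.

**Definition of $X$**: Choose a Lipschitz map $\Phi:\operatorname{spt}T\to S^n\subset\mathbb R^{n+1}$ which is smooth on $U$. We require that it maps a small open ball about $p$ onto $S^n\setminus\{\ast\}$ by an orientation preserving diffeomorphism, and everything else to $\ast$.

Let $X$ be $S^n$ with a metric for which $\Phi$ is an isometry on a neighbourhood of a smaller closed ball $U_1$ about $p$. Let $G_0:\mathcal Z\to\mathbb R^{n+1}$ be a bounded Lipschitz extension of $\Phi$. Below, $C$ does not depend on $i$ or on the small parameter $\eta>0$.

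**Definition of $G$**: We improve $G_0$ so that its derivative along $M_i$ is controlled. Choose finitely many disjoint closed balls $B^\alpha\subset U_1$ of radius at most $\eta$, and smaller concentric balls $K^\alpha$, with $Vol(U_1\setminus\bigcup K^\alpha)\le\eta$. We take the balls so small that positively oriented normal coordinates $x^\alpha$ on $B^\alpha$ have $(1+\eta)$-Lipschitz components.

By McShane's theorem, extend $x^\alpha$ to $y^\alpha:\mathcal Z\to\mathbb R^n$ with $(1+\eta)$-Lipschitz components. Extend $\Phi\circ(x^\alpha)^{-1}$ to a bounded $C$-Lipschitz map $\Phi^\alpha:\mathbb R^n\to\mathbb R^{n+1}$. Put
$$\chi^\alpha=\min\big(1,(2-L\,dist(\cdot,K^\alpha))_+\big).$$
Here $L$ is so large that the supports are disjoint and meet $\operatorname{spt}T$ only in $B^\alpha$. Define
$$
G=G_0+\sum_\alpha\chi^\alpha\,(\Phi^\alpha\circ y^\alpha-G_0).
$$
Then $G=\Phi$ on $\operatorname{spt}T$. Since $|\Phi^\alpha\circ y^\alpha-G_0|\le C\,dist(\cdot,K^\alpha)$, we have $|dG|\le C$ on each $M_i$.

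Choose open neighbourhoods $O^\alpha$ of $K^\alpha$ in $\mathcal Z$ on which $\chi^\alpha=1$ and $y^\alpha$ takes values in $x^\alpha(B^\alpha)$. On $O^\alpha$ we have $G=\Phi\circ(x^\alpha)^{-1}\circ y^\alpha$, and this lies in $S^n$.

Weak convergence of the currents and of the measures gives
$$
\int_{M_i}\chi^\alpha\det(dy^\alpha)\to\int_U\chi^\alpha\det(dx^\alpha)\ge(1-C\eta)\int_U\chi^\alpha,\qquad\int_{M_i}\chi^\alpha\to\int_U\chi^\alpha .
$$
Apply (11) to $dy^\alpha/(1+\eta)$, sum over $\alpha$, and use Cauchy–Schwarz. Regarding $G$ on $O=\bigcup O^\alpha$ as a map to $X$, we obtain
$$
\limsup_{i\to\infty}\int_{M_i\cap O}\mathfrak e(G)\le C\sqrt\eta.\tag{12}
$$

**Definition of $f_i$**: Since $|G|=1$ on $\operatorname{spt}T$, the volumes $v_i=Vol(M_i\cap\{|G|\le\frac34\})$ tend to zero.

Let $w_i(z)\in\mathbb Z$ be the winding number of $G|_{M_i}$ about $z\in\mathbb R^{n+1}$. On $\{|z|<\frac34\}$ it has total variation at most $Cv_i$. It converges there to $1$ in the sense of distributions, because $T_i\to T$ weakly and $\Phi$ has degree $1$. By the Poincaré inequality, $w_i\to1$ in $L^1$ on this ball.

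The function $|z|^{-n}$ is locally integrable in $\mathbb R^{n+1}$. By Fubini's theorem we can therefore choose, for large $i$, a point $z_i\notin G(M_i)$ with
$$
|z_i|\le\tfrac12,\qquad w_i(z_i)=1,\qquad\int_{M_i\cap\{|G|\le3/4\}}|G-z_i|^{-n}\le Cv_i .
$$
Let $\pi_z$ be the projection onto $S^n$ along rays from $z$. It is the identity on $S^n$. Put
$$
f_i=\pi_{z_i}\circ G|_{M_i},\qquad\psi_i=\max\big(1,(4|G-z_i|)^{-(n-2)/2}\big).
$$
Then $f_i:M_i\to X$ is Lipschitz of degree $1$, equals $G$ on $M_i\cap O$, and satisfies $|df_i|\le C\psi_i^{2/(n-2)}$. Moreover,
$$
\int_{M_i}\big(|\nabla\psi_i|^2+(\psi_i-1)^{q+1}\big)\le Cv_i\to0.\tag{13}
$$

**Final Conclusion**: Proposition 5.2 applies to the $f_i$ with a constant $\Lambda$ independent of $i$ and $\eta$. Fix $\delta\le\min(\delta_0,\sigma-scal(p))$ with $B:=B_\delta(\Phi(p))\subset\Phi(U_1)$.

Consider the set of points of $\mathcal Z\setminus O$ at which $|G|\le\frac34$, or $\pi_z(G)\in B$ for some $|z|\le\frac12$. It is closed and contains $f_i^{-1}(B)\setminus O$. Its intersection with $\operatorname{spt}T$ lies in $U_1\setminus\bigcup K^\alpha$. Hence
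$$\limsup_{i\to\infty}Vol\big(f_i^{-1}(B)\setminus O\big)\le\eta .$$
Combine this with (12), (13) and $\int_{M_i}(\sigma-scal)_+^{n/2}\to0$. Proposition 5.2 gives $c\,\delta^{N_2}\le C\sqrt\eta$. For small $\eta$ this is a contradiction, and Theorem 2 is proved. $\square$

## References

[AK] L. Ambrosio, B. Kirchheim, *Currents in metric spaces*, Acta Math. 185 (2000).

[Ba] R. Bamler, *A Ricci flow proof of a result by Gromov on lower bounds for scalar curvature*, Math. Res. Lett. 23 (2016).

[BW] S. Brendle, Y. Wang, *A dimension descent scheme for the positive mass theorem in arbitrary dimension*, arXiv:2604.08473.

[BZ] Y. Bi, J. Zhu, *Positive scalar curvature obstructions via singular dimension descent*, arXiv:2606.20528.

[G1] M. Gromov, *Dirac and Plateau billiards in domains with corners*, Cent. Eur. J. Math. 12 (2014).

[G2] M. Gromov, *Plateau–Stein manifolds*, Cent. Eur. J. Math. 12 (2014).

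[G3] M. Gromov, *Four lectures on scalar curvature*, in: Perspectives in Scalar Curvature, World Scientific (2023).

[KX] D. Kazaras, K. Xu, *Codimension 2 drawstrings with scalar curvature lower bounds*, arXiv:2501.09149.

[Ll] M. Llarull, *Sharp estimates and the Dirac operator*, Math. Ann. 310 (1998).

[Lo] J. Lohkamp, *Contracting maps and scalar curvature*, arXiv preprint (2018).

[LT] M.-C. Lee, P. Topping, *Metric limits of manifolds with positive scalar curvature*, arXiv preprint (2022).

[Ma] F. Maggi, *Sets of Finite Perimeter and Geometric Variational Problems*, Cambridge University Press (2012).

[MY] L. Mazurowski, X. Yao, *Scalar curvature under weak limits of manifolds*, preprint (cited from memory).

[O1] OpenAI, *An integral scalar curvature bound for real simplicial volume*, preprint, github.com/openai/math (2026).

[O2] OpenAI, *Positive scalar curvature forces rational inessentiality*, preprint, github.com/openai/math (2026).

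[Si] L. Simon, *Lectures on Geometric Measure Theory*, Australian National University (1983).

[So] C. Sormani, *Conjectures on convergence and scalar curvature*, in: Perspectives in Scalar Curvature, World Scientific (2023).

[SW] C. Sormani, S. Wenger, *The intrinsic flat distance between Riemannian manifolds and other integral current spaces*, J. Differential Geom. 87 (2011).

[SY] R. Schoen, S.-T. Yau, *On the structure of manifolds with positive scalar curvature*, Manuscripta Math. 28 (1979).

[WWXZ] G. Wang, J. Wang, Z. Xie, B. Zhu, *Scalar-mean rigidity theorem and Llarull's theorem for nonspin manifolds*, arXiv:2609.15907.
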